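\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dto}{\stackrel{d}{\to}}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\qedsymbol}{$\blacksquare$}

\title[Triangulations of high genus]{Asymptotic normality and enumeration\\ for triangulations of high genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in a uniformly random triangulation whose genus is proportional to its size, every finite family of local statistics is jointly asymptotically normal. Examples are the numbers of vertices of given degrees and the numbers of copies of given, possibly overlapping, patterns. The high moments used in the proof require the number of such triangulations up to a factor $1+o(1)$, and we determine this number explicitly.
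\end{abstract}

\maketitle

\section{Introduction}

Gao and Wormald \cite{GW} proved that, under mild conditions on $\mu_n$ and $\sigma_n$, a count $X_n$ satisfies $(X_n-\mu_n)/\sigma_n\dto N(0,1)$ as soon as
\[
\E[X_n]_k\sim\mu_n^k\exp\Big(\frac{k^2(\sigma_n^2-\mu_n)}{2\mu_n^2}\Big)
\]
for $k$ of order $\mu_n/\sigma_n$. Hitczenko and Wormald \cite{HW} extended this to random vectors and applied it to bins of finite capacity; see also \cite{BHJ}. The original application was to submaps of random planar maps, and the method has since given central limit theorems for overlapping patterns in planar maps \cite{DHW,Hai}. Its essential input is an enumeration. One has to compare, with relative error $o(1)$, the numbers of objects whose sizes differ by about $\sqrt n$.

For maps of high genus this input has been missing. Let $\tau(n,g)$ be the number of rooted triangulations of genus $g$ with $2n$ faces. Its asymptotics for fixed $g$ are due to Gao \cite{G}, following the work of Bender and Canfield \cite{BC} on general maps. For $g/n\to\theta$, Budzinski and Louf \cite{BL} identified the local limit of a random triangulation and showed that $\tau(n,g)=n^{2g}e^{f(\theta)n+o(n)}$ for an explicit $f$. For maps with a single face, which obey a linear recurrence, a sharp formula was obtained by Elvey Price, Fang, Louf and Wallner \cite{EFLW}. For triangulations with $0<\theta<1/2$, we know of no earlier proof of a sharp formula or of a central limit theorem for local statistics.

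We supply both. Theorem~\ref{t:count} gives $\tau(n,g)$ up to a factor $1+o(1)$. Theorem~\ref{t:clt} shows that all local statistics are jointly asymptotically normal on the scale $\sqrt n$, and gives a simple sufficient condition for the limit to be non-degenerate.

Several ideas are borrowed. The comparison of a recurrence with a random walk comes from \cite{EFLW}, and formulae of the kind we prove are anticipated there and in the physics literature \cite{MSW}. The peeling equation is solved for its largest perimeter in \cite{C,BL}; we carry this one order further. Deriving a differential equation for a characteristic function is the method of Stein and Tikhomirov \cite{T}.

A \emph{map} is a connected oriented surface obtained by gluing the sides of finitely many polygons in pairs. Loops and multiple edges are allowed. The sides are called \emph{darts}, and a map is \emph{rooted} if one dart is distinguished. A \emph{triangulation of size $n$} consists of $2n$ triangles. It has $6n$ darts and, in genus $g$, it has $n+2-2g$ vertices. We write $T_{n,g}$ for a uniformly random rooted triangulation of size $n$ and genus $g$.

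Distances are measured between faces, in the dual graph. The \emph{$r$-ball} at a dart consists of the triangles within distance $r$ of the one containing it, with all gluings among them, rooted at that dart. A real function $\xi$ of rooted triangulations has \emph{range} $r$ if it depends only on the $r$-ball at the root. Such a function is bounded. The \emph{local statistic} with \emph{kernel} $\xi$ is
\[
X(T)=\sum_{e}\xi(T,e),
\]
the sum being over all darts of $T$. We write $[x]_k$ for the falling factorial, and $C,c$ for positive constants whose values may change.

The enumeration is in Section~\ref{s:count}, the high moments in Section~\ref{s:fact}, and the central limit theorem in Section~\ref{s:clt}. Section~\ref{s:app} contains examples.

\section{Enumeration}\label{s:count}

For $0<s<1$ put $q=3-3s^2+2s^4$ and
\begin{gather*}
x=\frac{2s(3-2s^2)}{3(1-s^2)},\qquad z=\frac{1-s^2}{4(3-2s^2)^{3/2}},\qquad \theta=\frac12-\frac{\artanh s}{x},\\
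a=\frac{s(3-2s^2)^{3/2}}{\sqrt{(1-s^2)q}},\qquad v=\frac{s^4}{2q}-\frac\theta2 .
\end{gather*}
Differentiation gives
\begin{equation}\label{deriv}
\frac{dx}{ds}=\frac{2q}{3(1-s^2)^2},\qquad -x\frac{d\log z}{dx}=\frac{d(2x\theta)}{dx}=\frac{2s^4}{q}.
\end{equation}
So $x$ increases from $0$ to $\infty$, and $z$ decreases from $\Lambda=1/(12\sqrt3)$ to $0$. Since $s^4/q$ increases, $x\theta$ is a strictly convex function of $x$ vanishing at $0$. Hence $v=\frac x2\frac{d\theta}{dx}>0$, and $\theta$ increases from $0$ to $1/2$. Any one of $s,x,\theta$ may serve as the variable.

\begin{theorem}\label{t:count}
Uniformly for $g/n$ in a compact subset of $(0,1/2)$, as $n\to\infty$,
\[
\tau(n,g)\sim\frac{xa}{\pi\sqrt{6\pi v}}\;n^{-5/2}\Big(\frac{n}{ex}\Big)^{2g}z^{-n},
\]
where $x,z,a,v$ are evaluated at $\theta=g/n$.
\end{theorem}

We use two known formulae. In the plane, $\tau(n,0)=2^{2n+1}(3n)!!/((n+2)!\,n!!)$; see \cite{K}. The Goulden--Jackson recurrence \cite{GJ}, in the form given in \cite{BL}, states that for $n\ge2$
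\begin{align*}
(n+1)\tau(n,g)={}&4n(3n-2)(3n-4)\tau(n-2,g-1)+4(3n-1)\tau(n-1,g)\\
&+4\sum_{i+j=n-2}\ \sum_{g_1+g_2=g}(3i+2)(3j+2)\tau(i,g_1)\tau(j,g_2).
\end{align*}
All indices in the sums are non-negative, and $\tau(n,-1)=0$. The non-zero initial values are $\tau(0,0)=1$, $\tau(1,0)=4$ and $\tau(1,1)=1$.

For a positive integer $N$ let
\[
u_n=u_n(N)=(3n+2)\sum_g\tau(n,g)N^{-2g},\qquad b_n=(3n+2)\tau(n,0).
\]
Then $u_0=b_0=2$ and $u_1-b_1=5N^{-2}$. With $\kappa_n=3-1/(n+1)$, we have for $n\geq 2$
\begin{equation}\label{rec}
u_n=\kappa_n\Big(\frac{4n(3n-2)}{N^2}u_{n-2}+4u_{n-1}+4\sum_{i+j=n-2}u_iu_j\Big).
\end{equation}
In particular $u_n$ increases with $n$. The $b_n$ satisfy \eqref{rec} without its first term.

Let $R(\zeta)=\sum_{m\ge1}R_m\zeta^m$, where $R_1=12$ and, for $m\ge2$,
\[
R_m=24b_{m-2}=\frac{3\cdot4^m(3m-4)!!}{m!\,(m-2)!!}.
\]
By Lagrange inversion, $12\zeta=R\sqrt{1-2R/3}$, and $R$ has radius of convergence $\Lambda$. Consequently
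\begin{equation}\label{y}
y:=R(z)=\frac{3(1-s^2)}{3-2s^2},\qquad 36x^2z^2=\frac{s^2}{3-2s^2}=1-y .
\end{equation}
Thus $H(\zeta,x):=R(\zeta)+36x^2\zeta^2$ satisfies $H(z(x),x)=1$. Also $6xz<1$, and $6xz\to1$ as $x\to\infty$. The linear part of \eqref{rec} has coefficients
\[
c_m(n)=\frac{\kappa_n}{3}\Big(R_m+\frac{12n(3n-2)}{N^2}\mathbf 1_{m=2}\Big).
\]
Since $u_i\ge b_i$, we have $u_n\ge\sum_{m\le M}c_m(n)u_{n-m}$ whenever $n>2M$. The first lemma bounds what this inequality omits.

\begin{lemma}\label{l:apriori}
Fix $\delta>0$. For all large $N$ and all $n\ge\delta N$,
\[
u_iu_{n-2-i}\le Ce^{-ci}u_n\quad(0\le i\le n/2-1),\qquad
\sum_{i\le n/2-1}(u_i-b_i)u_{n-2-i}\le \frac{Cu_n}{n^{2}},
\]
where $C$ and $c$ depend only on $\delta$.
\end{lemma}

\begin{proof}
Let $\eps>0$ be small in terms of $\delta$, and in particular so small that $(1+\eps)z(\delta/3)<\Lambda$. We claim that for $l\ge k\ge\delta N/3$ and $\zeta=(1+\eps)z(k/N)$,
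\begin{equation}\label{growth}
u_k\le C\zeta^{l-k}u_l\ \text{ if $l-k$ is even},\qquad u_k\le C\zeta^{l-k-1}u_l\ \text{ always}.
\end{equation}
The second bound follows from the first, as $u_{l-1}\le u_l$ and $\zeta<1$.

If $k/N$ exceeds a sufficiently large constant, then $c_2(j)\zeta^2\ge1$ for all $j\ge k$, which gives the first bound. Otherwise $\zeta$ is bounded away from $0$. Since $H(\zeta,k/N)\ge1+\eps$, there is a constant $M$ with $\sum_{m\le M}c_m(j)\zeta^m\ge1$ for all $j\ge k$. By induction on $l$,
\[
u_l\zeta^l\ge\min_{k\le j<k+M}u_j\zeta^j\ge\zeta^Mu_k\zeta^k .
\]
This proves \eqref{growth}.

Now put $x=n/N$, $\zeta_0=(1-\eps)z(x/2)$ and $U(\zeta)=\sum_{i\le n/2}(u_i-b_i)\zeta^i$. Subtract the recurrence for $b_i$ from \eqref{rec} and use $\kappa_i<3$. For $0\le\zeta\le\zeta_0$ this gives
\[
U\le H(\zeta,x/2)\,U+12\zeta^2U^2+CN^{-2}\zeta .
\]
The last term bounds $5N^{-2}\zeta+36N^{-2}\sum_i i^2b_{i-2}\zeta^i$. We have $H(\zeta,x/2)\le1-\eps$, and $U$ is continuous with $U(0)=0$. For large $N$ it follows that
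\begin{equation}\label{U}
U(\zeta_0)\le CN^{-2}\zeta_0 .
\end{equation}

Let $\alpha=\sup_{x\ge\delta}z(3x/4)/z(x/2)$. Then $\alpha<1$, because the ratio tends to $2/3$. Given $i\le n/2-1$, put $k=n-2-i$ and $l=n-2\lfloor i/4\rfloor\ge3n/4$. Note that $z(k/N)\le(1+\eps)z(x/2)$ for large $N$. Apply the second bound in \eqref{growth} from $k$ to $l$, and the first from $l$ to $n$. For small enough $\eps$ we obtain
\[
u_{n-2-i}\le C(1+\eps)^{2i}\alpha^{i/2}z(x/2)^{i+1}u_n\le Ce^{-ci}\zeta_0^{i+1}u_n .
\]
The first assertion follows since $u_i\zeta_0^i$ is bounded, by \eqref{U}. The second follows from \eqref{U} and $\zeta_0\le N/(3n)$.
\end{proof}

Define $S(x)=-x\log z-2x\theta$. By \eqref{deriv}, $S'=-\log z$.

\begin{lemma}\label{l:u}
Fix $\delta>0$. As $N\to\infty$, uniformly for $x=n/N\ge\delta$,
\[
u_n(N)=\big(1+O(1/N)\big)\frac{\sqrt3}{\pi N}\,a(x)e^{NS(x)} .
\]
\end{lemma}

\begin{proof}
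We may take $\delta\le1$. Let $\omega_n=a(n/N)e^{NS(n/N)}$ and $L_n=\lceil\log^2n\rceil$. By Lemma~\ref{l:apriori}, for $n\ge\delta N/4$,
\begin{equation}\label{lin}
\sum_{m\le L_n}c_m(n)u_{n-m}=\big(1+O(n^{-2})\big)u_n .
\end{equation}

We first show that $\omega_n$ also satisfies \eqref{lin}. The functions $xz$ and $a^2/x$ are positive and analytic in $1/x$, including at $1/x=0$. So the $j$th derivatives of $S'$ and $\log a$ are $O(x^{-j})$ for $j=1,2$. Hence, for $m\le L_n$,
\[
\frac{\omega_{n-m}}{\omega_n}=z^m\Big(1+\frac{m^2S''}{2N}-\frac{ma'}{Na}+O\Big(\frac{m^4}{n^2}\Big)\Big).
\]
The numbers $\pi_m=(R_m+36x^2\mathbf 1_{m=2})z^m$ sum to $1$ and are uniformly $O(e^{-cm})$. With $h_j=\sum_m m^j\pi_m$ we get
\[
\sum_{m\le L_n}c_m(n)\frac{\omega_{n-m}}{\omega_n}
=1+\frac1N\Big(\frac{h_2S''}2-\frac{h_1a'}a-\frac{1+2(1-y)}{3x}\Big)+O(n^{-2}).
\]
Termwise differentiation gives $h_1'=-h_2S''+4(1-y)/x$. So the coefficient of $1/N$ is
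\[
-h_1\big(\log(a\sqrt{h_1})\big)'+\frac{1-4y/3}{x}.
\]
From \eqref{deriv} and \eqref{y},
\[
h_1=\frac{q}{s^2(3-2s^2)},\qquad a\sqrt{h_1}=\frac{3-2s^2}{\sqrt{1-s^2}},\qquad h_1\frac{ds}{dx}=\frac{1-s^2}{sx}.
\]
It follows that $h_1(\log(a\sqrt{h_1}))'$ and $(1-4y/3)/x$ both equal $(2s^2-1)/((3-2s^2)x)$. The coefficient of $1/N$ therefore vanishes.

We next show that $\varrho_n=u_n/\omega_n$ is nearly constant. For $n\ge\delta N/4$ we now have
\[
\varrho_n=\big(1+O(n^{-2})\big)\sum_{m\le L_n}\pi_{n,m}\varrho_{n-m},
\]
where the $\pi_{n,m}$ are probabilities proportional to $c_m(n)\omega_{n-m}$. They satisfy $\pi_{n,m}\le Ce^{-cm}$, and $\pi_{n,1}\ge c$ when $n\le\delta N$. Consider the Markov chain that steps from $n$ to $n-m$ with probability $\pi_{n,m}$. Start it at $n$ and stop it at a state $Z$, no later than when it falls below $\delta N/4$. The chain is strictly decreasing, so the errors are summable and
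\begin{equation}\label{mart}
\varrho_n=\big(1+O(1/N)\big)\E\varrho_Z .
\end{equation}

Let $\delta N/4\le j\le3\delta N/4$. From any state $n\ge j$, the chain visits $j$ with probability at least $c$. Indeed, for a large constant $m_0$ it jumps over the interval $[j,j+m_0]$ with probability at most $1/2$, and from inside that interval it reaches $j$ by at most $m_0$ unit steps. By \eqref{mart}, $\varrho_j\le C\varrho_n$.

Now start two independent chains at $n,n'\ge\delta N$, and stop each when it is at most $\delta N/2$. Both stop in $[\delta N/4,\delta N/2]$. Choose at least $cN/L_N$ points in $(\delta N/2,3\delta N/4]$, spaced $2L_N$ apart. No step passes two of these points. So, except with probability $\exp(-cN/L_N)$, the two chains visit a common one, after which we let them move together. Hence \eqref{mart} gives
\begin{equation}\label{const}
\varrho_n=\big(1+O(1/N)\big)\varrho_{n'}\qquad(n,n'\ge\delta N).
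\end{equation}

It remains to find $\lim_{n\to\infty}\varrho_n$ for fixed $N$. Let $\lambda_1,\dots,\lambda_N$ have the Gaussian unitary density
\[
Z_N^{-1}\prod_{i<j}(\lambda_i-\lambda_j)^2e^{-|\lambda|^2/2},\qquad Z_N=(2\pi)^{N/2}\prod_{j\le N}j!\,.
\]
By Wick's formula \cite{BIZ}, $\E(\sum\lambda_i^3)^{2n}$ is the sum of $N^{\#\text{vertices}}$ over all gluings, connected or not, of $2n$ labelled triangles. Let $A_n$ be this sum divided by $(2n)!\,9^n$. The connected gluings contribute $N^{n+2}u_n/(6n(3n+2))$ to $A_n$, and the others contribute at most $\sum_{0<i<n}A_iA_{n-i}$.

The function $\frac13\log|\sum t_i^3|-\frac12|t|^2$ attains its maximum only at the unit coordinate vectors and their negatives, and these maxima are non-degenerate. By Laplace's method, the expectation is concentrated where one $\lambda_i$ is $\pm\sqrt{6n}+O(\log n)$ and the rest are $O(\log n)$. There $(\sum_j\lambda_j^3)^{2n}\sim\lambda_i^{6n}$. Hence
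\[
\E\Big(\sum\lambda_i^3\Big)^{2n}\sim\frac{NZ_{N-1}}{Z_N}\int_{\mathbb R}\lambda^{6n+2N-2}e^{-\lambda^2/2}\,d\lambda=\frac{(6n+2N-3)!!}{(N-1)!}.
\]
So $A_n\sim(6n/e)^n(6n)^{N-1}/((N-1)!\sqrt{2\pi n})$. Since $A_n=\Theta(6^nn!\,n^{N-2})$, disconnected gluings are negligible, and $u_n\sim18n^2N^{-n-2}A_n$.

As $x\to\infty$ we have $1-s^2\sim2/(3x)$, and so
\[
a\sim\tfrac12\sqrt{3x},\qquad S=(x+1)\log(6x)-x+1+O(1/x).
\]
Therefore
\[
\lim_{n\to\infty}\varrho_n=\frac{2\sqrt3\,(N/e)^N}{\sqrt{2\pi}\,N^{3/2}(N-1)!}=\big(1+O(1/N)\big)\frac{\sqrt3}{\pi N}.
\]
Letting $n'\to\infty$ in \eqref{const} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Let $x$ correspond to $\theta=g/n$, and let $N$ be an integer nearest to $n/x$. Define a random genus $G$ by
\[
\Prob(G=j)=(3n+2)\tau(n,j)N^{-2j}/u_n(N).
\]
We prove a local limit theorem for $G$.

Put $N_t=Ne^{-t/2}$ and $K(t)=N_tS(n/N_t)$. Then $K'(t)=n\theta(n/N_t)$. So $K'(0)=g+O(1)$ and $K''(0)\sim nv$, and $K'''=O(n)$ near $0$. If $t=O(n^{-1/2})$ and $N_t$ is an integer, Lemma~\ref{l:u} gives
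\[
\E e^{t(G-g)}=e^{-tg}\,u_n(N_t)/u_n(N)\sim e^{nvt^2/2}.
\]
These values of $t$ have spacing $O(1/n)$. By convexity, the moment generating function of $(G-g)/\sqrt{nv}$ tends to $e^{t^2/2}$ everywhere. Hence $(G-g)/\sqrt{nv}\dto N(0,1)$.

For $|t|\le\pi$, let $\phi_k$ be the modulus of $u_k$ after $N^{-2}$ is replaced by $N^{-2}e^{\ii t}$, divided by $u_k$. Thus $\phi_k\le1$ and $\phi_n=|\E e^{\ii tG}|$. For $n/2<k\le n$, group the terms of \eqref{rec} according to the largest index $k-m$ that they contain. Let $\pi'_m$ be the share of the $m$th group in $u_k$. By Lemma~\ref{l:apriori}, $\pi'_m\le Ce^{-cm}$.

After the replacement, the group $m=2$ has coefficient $\kappa_k(16+4k(3k-2)N^{-2}e^{\ii t})$. Both summands have modulus of order $1$, and $u_{k-2}\ge cu_k$ by Lemma~\ref{l:u}. Hence
\[
\phi_k\le\sum_{m\ne2}\pi'_m\phi_{k-m}+(\pi'_2-ct^2)\phi_{k-2},\qquad \pi_2'-ct^2\ge0 .
\]
For a small enough $c'>0$ we have $\sum_m\pi'_me^{c'mt^2}\le1+ct^2$. Induction then gives $\phi_k\le e^{-c't^2(k-n/2)}$, which is trivially true for $k\le n/2$. So $|\E e^{\ii tG}|\le e^{-c'nt^2/2}$. Fourier inversion and dominated convergence now yield $\Prob(G=g)\sim(2\pi nv)^{-1/2}$, that is,
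\begin{equation}\label{llt}
\tau(n,g)\sim\frac{N^{2g}u_n(N)}{3n\sqrt{2\pi nv}} .
\end{equation}
The function $2g\log N+NS(n/N)$ is stationary at $N=n/x$, and its second derivative is $O(1/n)$ nearby. So we may replace $N$ by $n/x$ after inserting Lemma~\ref{l:u} in \eqref{llt}. This gives the stated formula.
\end{proof}

The stationary value just used has derivative $-\log z$ in $n$ and $2\log(n/x)$ in $g$. Put
\[
\beta=-\theta\,\frac{d\log z}{d\theta}=\frac{\theta s^4}{qv}>0 .
\]
Taylor's formula shows that, uniformly for $k=O(n^{3/5})$ and with $z,\beta$ evaluated at $g/n$,
\begin{equation}\label{ratio}
\frac{\tau(n+k,g)}{\tau(n,g)}\sim z^{-k}e^{-\beta k^2/(2n)},\qquad \frac{\tau(n,g-1)}{\tau(n,g)}=O(n^{-2}).
\end{equation}

\section{Factorial moments}\label{s:fact}

From now on $g/n\to\theta\in(0,1/2)$, and $z$ denotes the value at $g/n$. Let $D$ be the number of vertices of degree $2$, and put $\mu=3nz$.

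\begin{lemma}\label{l:fact}
Uniformly for $k=O(\sqrt n)$,
\[
\E[D(T_{n,g})]_k\sim\mu^k\exp\Big(-\Big(\frac53+\beta\Big)\frac{k^2}{2n}\Big).
\]
\end{lemma}

\begin{proof}
The two triangles at a vertex of degree $2$ form a \emph{lune}, a disc with two boundary sides. In a triangulation of size at least $2$, different lunes share no triangle, since otherwise two triangles would be glued along all three sides. Collapsing $k$ labelled lunes to edges therefore leaves a triangulation of size $n-k$ and genus $g$. Conversely, any such triangulation can be expanded by distributing $k$ labelled lunes into ordered lists on its $3(n-k)$ edges.

Weight each unrooted triangulation by the reciprocal of its number of automorphisms, so that the total weight in size $n$ is $\tau(n,g)/(6n)$. Then
\[
\E[D(T_{n,g})]_k=\frac{n}{n-k}\,\frac{\tau(n-k,g)}{\tau(n,g)}\prod_{j=0}^{k-1}\big(3(n-k)+j\big),
\]
and \eqref{ratio} gives the result.
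\end{proof}

By separating the cases $D\ge\mu/2$ and $D<\mu/2$, we also have
\begin{equation}\label{second}
\E\big([D]_k^2\big)\le e^{O(k^2/n)}\,\E[D]_{2k}+(\mu/2)^{2k}\qquad(k=O(\sqrt n)).
\end{equation}
These moments let us compare nearby sizes.

\begin{lemma}\label{l:compare}
Let $k\to\infty$ with $k=o(\sqrt n)$. Uniformly over local statistics $X$ whose kernels have fixed range and a fixed bound,
\[
\E e^{\ii X(T_{n+k,g})/\sqrt n}-\E e^{\ii X(T_{n,g})/\sqrt n}\to0 .
\]
\end{lemma}

\begin{proof}
On $T_{n+k,g}$ let $L=[D]_k/\E[D]_k$. By Lemma~\ref{l:fact} and \eqref{second}, applied in size $n+k$, we have $\E L^2\to1$. So $\E|L-1|\to0$. Bias $T_{n+k,g}$ by $L$, and collapse $k$ lunes chosen at random. By the preceding proof, the result is distributed as $T_{n,g}$, up to rooting. Each collapse changes $X$ by $O(1)$, so the total change is $o(\sqrt n)$.
\end{proof}

\section{Local statistics}\label{s:clt}

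\begin{theorem}\label{t:clt}
Let $X_1,\dots,X_d$ be local statistics with kernels $\xi_1,\dots,\xi_d$. There are continuous functions $m(\xi_i;\cdot)$ on $(0,1/2)$, and matrices $\Sigma(\theta)$, such that whenever $g/n\to\theta\in(0,1/2)$,
\[
\left(\frac{X_i(T_{n,g})-6n\,m(\xi_i;g/n)}{\sqrt n}\right)_{i\le d}\dto N(\mathbf 0,\Sigma(\theta)).
\]
The matrix $\Sigma(\theta)$ is non-singular unless some non-trivial linear combination of the $X_i$ is, for every large $l$, constant on the planar triangulations of size $l$.
\end{theorem}

The proof first lets the size fluctuate, so that pieces of different sizes can be exchanged. Lemma~\ref{l:compare} then fixes the size.

A \emph{patch} $P$ is a disc made by gluing triangles along some of their sides. It has a root dart, and one of its $p\ge1$ unglued sides is distinguished. We call $p$ its \emph{perimeter}. Let $\cM_p$ be the set of rooted maps whose root face has $p$ sides and whose other faces are triangles, and let $\cM_0$ consist of the one-vertex map. We write $|\cdot|$ for the number of triangles, not counting the root face in the case of $\cM_p$.

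Substituting $P$ for the root face of $M\in\cM_p$ gives a triangulation $P\circ M$ of the same genus as $M$, which we root at the root of $P$. The map $M\mapsto P\circ M$ is injective. Its image consists of the triangulations that \emph{contain} $P$ at the root, meaning that the triangles of $P$ appear as distinct faces, glued as in $P$. Let $\mathbf 1_P$ be the indicator of this image.

Fix a patch $F_p$ of each perimeter $p$, with $F_3$ a single triangle. Let
\[
W_p=\sum_{M\in\cM_p\ \text{planar}}z^{|M|/2}.
\]
Since $M\mapsto F_p\circ M$ is injective and $z$ stays below $\Lambda$, this series converges even with an extra factor $e^{c|M|}$.

Choose an unglued side of a patch $P$. The \emph{successors} of $P$ at this side are the following patches.
\begin{itemize}
\item Attach a new triangle to the side.
\item Glue the side to another unglued side, creating two boundaries whose lengths sum to $p-2$. Close one of them with a planar map, the other having positive length.
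\end{itemize}
A triangulation of positive genus that contains $P$ contains at most one successor. A successor is \emph{small} if it is of the first kind, or if its planar map has at most $n^{1/10}$ triangles. We say that the step \emph{fails} for $M$ if $P\circ M$ contains no small successor.

\begin{lemma}\label{l:fail}
Fix $p$, and let $|l/2-n|\le2n^{3/5}$. The number of $M\in\cM_p$ of genus $g$ with $|M|=l$ for which a given step fails is $O(\tau(\lfloor l/2\rfloor,g)/n)$.
\end{lemma}

\begin{proof}
If the step fails, the chosen side is glued to another side of the root face of $M$. Deleting this edge creates two faces, of lengths $p_1,p_2\ge1$. Fill them with $F_{p_1}$ and $F_{p_2}$. For given $p_1$ this operation is injective.

If the result is connected, it is a triangulation of genus $g-1$ and size $l/2+O(1)$, with a root and one further marked dart. By \eqref{ratio} there are $O(\tau(\lfloor l/2\rfloor,g)/n)$ of these.

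Otherwise we obtain two rooted triangulations whose genera sum to $g$. Their sizes $i\le j$ satisfy $i+j+2=n'$ for some $n'=l/2+O(1)$. The first of them has positive genus or has $i>n^{1/10}/2$. Choose $N$ for $(n',g)$ as in \eqref{llt}. The number of such pairs is at most
\[
\frac{CN^{2g}}{n}\sum_{i\le j}\big(u_i-b_i+u_i\mathbf 1_{i>n^{1/10}/2}\big)u_j .
\]
By Lemma~\ref{l:apriori} and \eqref{llt}, this is $O(n^{-3}N^{2g}u_{n'})=O(n^{-3/2}\tau(n',g))$.
\end{proof}

For a triangulation $T$ let $\nu(T)=|T|/2$ be its size. This is the local statistic with kernel $1/6$. Let $w$ be the probability distribution on rooted triangulations of genus $g$ with
\[
w(T)\ \text{ proportional to }\ z^{\nu(T)}\,\mathbf 1_{|\nu(T)-n|\le n^{3/5}} .
\]
By \eqref{ratio}, $(\nu-n)/\sqrt n\dto N(0,1/\beta)$ under $w$. Given a local statistic $X$, put
\[
J(\eta)=\sum_Tw(T)\,\eta(T)\,e^{\ii X(T)/\sqrt n}.
\]

\begin{lemma}\label{l:expand}
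For each function $\eta$ of finite range there are real coefficients $m(\eta)$ and $\gamma(\eta,X)$, the latter linear in $X$, such that
\[
J(\eta)=\Big(m(\eta)+\frac{\ii\,\gamma(\eta,X)}{\sqrt n}\Big)J(1)+O(1/n).
\]
The coefficients are continuous functions of $\theta$, evaluated here at $g/n$. The error is uniform over $X$ whose kernels have a fixed range $r$ and a fixed bound. The functional $m$ is linear and monotone, and $m(\mathbf 1_P)>0$ for every patch $P$.
\end{lemma}

\begin{proof}
All perimeters below are bounded. Write $J(P)=J(\mathbf 1_P)$ and $j_p=z^{-|F_p|/2}J(F_p)$.

\emph{Exchanging patches.} Let $P$ have perimeter $p$ and $|P|=O(n^{1/10})$. Define
\[
\Delta_P(F_p\circ M)=X(P\circ M)-X(F_p\circ M),
\]
and put $\Delta_P=0$ on triangulations not containing $F_p$. Only darts in the patch, or within distance $r$ of it, contribute to this difference. Hence $\Delta_P=O(|P|)$, and $\Delta_P$ has range $2r+|F_p|$, which does not depend on $|P|$.

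We have $w(P\circ M)=z^{(|P|-|F_p|)/2}w(F_p\circ M)$, unless the size is within $O(n^{1/10})$ of $n\pm n^{3/5}$. By \eqref{ratio}, those sizes have total weight $O(e^{-cn^{1/5}})$. Expanding $e^{\ii\Delta_P/\sqrt n}$ gives
\begin{equation}\label{exch}
z^{-|P|/2}J(P)=j_p+\frac{\ii}{\sqrt n}\,z^{-|F_p|/2}J(\Delta_P)+O(|P|^2/n).
\end{equation}

\emph{Exploring a ball.} Let $\eta$ have range $\rho$. Start from the root triangle. As long as some triangle within distance $\rho$ of it, in the current patch, has an unglued side, choose such a side by a fixed rule and pass to a successor. There are at most $9\cdot2^\rho$ steps, and each increases the perimeter by at most $1$. The final patch $P$ determines a value $\eta(P)$ of $\eta$.

Index the patches that can arise by their sequences of steps. By the remark on $W_p$, the sum of $z^{|P|/2}e^{c|P|}$ over all of them is finite. This justifies all summations over $P$ below. It also allows us to include or omit the non-small steps in such series at a cost of $O(e^{-cn^{1/10}})$.

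By Lemma~\ref{l:fail} and \eqref{ratio}, the $w$-probability of reaching $P$ by small steps and then failing is $O(z^{|P|/2}/n)$. Therefore
\begin{equation}\label{explore}
J(\eta)=\sum_P\eta(P)J(P)+O(\|\eta\|_\infty/n),
\end{equation}
the sum being over final patches reached by small steps. In the same way, a single step from $F_p$ gives
\begin{equation}\label{step}
J(F_p)=\sum_{P\text{ a small successor of }F_p}J(P)+O(1/n).
\end{equation}

\emph{The leading term.} The middle term of \eqref{exch} is $O(|P|/\sqrt n)$. Substituting in \eqref{step} yields
\begin{equation}\label{tutte}
j_p=\sqrt z\,j_{p+1}+2\sum_{l=1}^{p-2}W_{p-2-l}\,j_l+O(n^{-1/2})\qquad(p\ge1).
\end{equation}
Also $j_3=z^{-1/2}J(1)$. The equations for $p=2,1$ determine $j_2,j_1$, and those for $p=3,4,\dots$ successively determine $j_4,j_5,\dots$. Thus $j_p=C_pJ(1)+O(n^{-1/2})$, where the $C_p$ solve \eqref{tutte} with no error term and with $C_3=z^{-1/2}$. From \eqref{exch} and \eqref{explore},
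\begin{equation}\label{zero}
J(\eta)=m(\eta)J(1)+O(\|\eta\|_\infty n^{-1/2}),\qquad m(\eta)=\sum_P\eta(P)z^{|P|/2}C_{p(P)},
\end{equation}
where $p(P)$ is the perimeter of $P$. The implied constant depends on $\eta$ only through its range.

Taking $X=0$ shows that, at every $\theta$, $m(\eta)$ is the limit of the $w$-mean of $\eta$. So $m$ is linear, monotone and independent of our choices. Moreover $m(\mathbf 1_P)=z^{|P|/2}C_{p(P)}$, by \eqref{exch}, whence all $C_p\ge0$. Since $C_1=\sqrt z$, $C_2=1$ and $C_{p+2}\ge2C_p$, all $C_p$ are positive.

\emph{The next term.} Apply \eqref{zero} to $\Delta_P$. Then \eqref{exch} becomes
\[
z^{-|P|/2}J(P)=j_p+\frac{\ii}{\sqrt n}\,z^{-|F_p|/2}m(\Delta_P)J(1)+O(|P|^2/n),
\]
where $m(\Delta_P)$ is real, linear in $X$, and $O(|P|)$. Substitute this in \eqref{step}. We recover \eqref{tutte}, with its error replaced by $\ii B_pJ(1)/\sqrt n+O(1/n)$ for some real $B_p$ linear in $X$. Solving as before gives
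\[
j_p=(C_p+\ii C_p'/\sqrt n)J(1)+O(1/n),
\]
with $C'_p$ real and linear in $X$. Now \eqref{explore} gives the asserted expansion. All the series involved converge uniformly for $z$ in compact subsets of $(0,\Lambda)$, so the coefficients are continuous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:clt}]
Let $T^*$ have probabilities proportional to $w(T)/\nu(T)$. Until further notice, expectations refer to $T^*$. Given its size, $T^*$ is uniform, and its distribution is within $o(1)$ of $w$ in total variation.

For a local statistic $Y$ with kernel $\eta$, put $Y^\circ=Y-6m(\eta;g/n)\nu$. The average of $\eta-m(\eta)$ over the darts of $T$ is $Y^\circ/(6\nu)$. Hence Lemma~\ref{l:expand} gives
\begin{equation}\label{stein}
n^{-1/2}\,\E\big(Y^\circ e^{\ii X/\sqrt n}\big)=6\ii\,\gamma(\eta,X)\,\E e^{\ii X/\sqrt n}+o(1),
\end{equation}
with the same uniformity in $X$.

Linear combinations of local statistics are local, and $m$ is linear. By the Cram\'er--Wold device, it suffices to treat a single statistic $X$, with kernel $\xi$. Let
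\[
\varphi_n(t,t')=\E\exp\Big(\ii\,\frac{tX^\circ+t'(\nu-n)}{\sqrt n}\Big).
\]
Let $A$ and $B$ be the limits of $6\gamma(\xi,X^\circ)$ and $6\gamma(\xi,\nu)$; they depend only on $\xi$ and $\theta$. By \eqref{stein}, uniformly on compact sets,
\[
\partial_t\varphi_n=-(At+Bt')\varphi_n+o(1).
\]
Also $\varphi_n(0,t')\to e^{-t'^2/(2\beta)}$. Solving the differential equation,
\[
\varphi_n(t,t')\to\exp\Big(-\frac{At^2}2-Btt'-\frac{t'^2}{2\beta}\Big).
\]
So $(X^\circ,\nu-n)/\sqrt n$ converges to a centred normal vector $(Z_1,Z_2)$. The conditional law of $Z_1$ given $\eps\le Z_2\le2\eps$ tends, as $\eps\to0$, to $N(0,\sigma^2)$ with $\sigma^2=A-\beta B^2$.

By a diagonal argument there are $k_n\to\infty$, with $k_n=o(\sqrt n)$, such that $X^\circ/\sqrt n\dto N(0,\sigma^2)$ conditionally on $k_n\le\nu-n\le2k_n$. Under this conditioning, $T^*$ is a mixture of the $T_{n+k,g}$ with $k_n\le k\le2k_n$. Lemma~\ref{l:compare}, applied to $tX^\circ$, gives $X^\circ(T_{n,g})/\sqrt n\dto N(0,\sigma^2)$. This is the first assertion.

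For the second, suppose that $X$ is non-constant on planar triangulations of size $l$ for arbitrarily large $l$. We must show that $\sigma^2>0$. A \emph{flip} replaces an edge between two distinct triangles by the other diagonal of the quadrilateral they form. Any two planar triangulations of the same size are connected by flips \cite{Hat}. So in some arbitrarily large planar triangulation, a flip changes $X$ by an amount $\Delta\ne0$.

Let $\eta^\pm$ indicate that flipping the root edge changes $X$ by $\pm\Delta$, and let $Y^\pm$ be the corresponding statistics. These kernels have a range that depends only on the range of $\xi$. Root our planar triangulation at the flipped edge, unglue an edge outside the ball that determines $\eta^+$, and keep the component of the root. This gives a patch $P$ with $\eta^+\ge\mathbf 1_P$, so $m(\eta^+)>0$.

Flipping the root edge, by turning it counterclockwise, maps $\{\eta^+=1\}$ bijectively onto $\{\eta^-=1\}$. It preserves size and genus. Hence $m(\eta^+)=m(\eta^-)$. Put $\eta=\eta^+-\eta^-$ and $Y=Y^+-Y^-$, so that $Y^\circ=Y$.

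Assume that $\sigma^2=0$, and put $\tilde X=X^\circ-\beta B\nu$. Then, for $T^*$,
\[
\Psi_t:=\exp\big(\ii t(\tilde X+\beta Bn)/\sqrt n\big)\to1\quad\text{in probability}.
\]
The flip bijection gives $\E(Y^+\Psi_t)=e^{-\ii t\Delta/\sqrt n}\,\E(Y^-\Psi_t)$, and hence
\[
n^{-1/2}\E(Y\Psi_t)\to-6\ii t\Delta\,m(\eta^+).
\]
Comparing with \eqref{stein}, we find $\gamma(\eta,\tilde X)\to-\Delta\,m(\eta^+)$. Now use \eqref{stein} to differentiate $\E(\Psi_te^{\ii t'Y/\sqrt n})$ in $t'$, and integrate from $t'=0$ to $t'=1$. The result is
\[
\E\big(\Psi_te^{\ii Y/\sqrt n}\big)\to\exp\big(6t\Delta\,m(\eta^+)-3\gamma(\eta,Y)\big).
\]
For a suitable $t$ the right side exceeds $1$, which is impossible. So $\sigma^2>0$.
\end{proof}

\section{Some applications}\label{s:app}

Let $S_l$ be the planar triangulation made of $l$ lunes arranged in a cycle. It has size $l$, two poles of degree $2l$, and $l$ vertices of degree $2$.

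\subsection{Vertices of given degrees}
The number $D_k$ of vertices of degree $k$ is a local statistic. So $(D_1,\dots,D_d)$ is asymptotically normal for each fixed $d$. We show that its limiting covariance matrix is non-singular.

Suppose that $\sum_k\alpha_kD_k$, with $\alpha_k=0$ for $k>d$, is constant on planar triangulations of some large size $l$. Its value is then $l\alpha_2$, the value on $S_l$. Consider the following operation: double an edge, and inside the resulting digon place a loop at one endpoint, enclosing a new vertex of degree $1$. This adds $1$ to the size and $1$ to the degree of the other endpoint.

Applying it between the poles of $S_{l-1}$ shows that $\alpha_1=\alpha_2$. Next apply it $k-2$ times between one vertex of degree $2$ in $S_{l-k+2}$ and a pole, with the loops at the pole. This shows that $\alpha_k=\alpha_2$ for $3\le k\le d+1$. Since $\alpha_{d+1}=0$, all the $\alpha_k$ vanish.

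\subsection{Copies of a pattern}
Let $P$ be any patch, and let $X_P$ be the local statistic with kernel $\mathbf 1_P$. It counts rooted copies of $P$, which may overlap in any way. By Theorem~\ref{t:clt}, any finite family of these counts is jointly asymptotically normal.

If $P$ has an interior vertex, of degree $k$ say, then $X_P$ has positive limiting variance. Indeed, closing $P$ with a planar map and inserting lunes along its boundary gives planar triangulations of every large size $l$ that contain $P$. On the other hand, for large $l$, either $S_l$ or the bipyramid over an $l$-cycle has no vertex of degree $k$.

\subsection{Vertices of degree two}
Here the high moments identify the limit. Lemma~\ref{l:fact} with $k=1$ shows that the centring in Theorem~\ref{t:clt} is $\mu=3nz$. So $(D-\mu)/\sqrt n\dto Z$, where $Z$ is $N(0,\sigma^2)$ for some $\sigma$. For $k\sim\sqrt n$,
\[
[D]_k/\mu^k\dto\exp\Big(\frac{Z}{3z}-\frac1{6z}\Big).
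\]
The left side is bounded in $L^2$ by \eqref{second}, so its mean converges. Comparison with Lemma~\ref{l:fact} gives
\[
\frac{D(T_{n,g})-3n\,z(g/n)}{\sqrt n}\dto N\big(0,\ 3z-15z^2-9\beta z^2\big),
\]
where the variance is evaluated at $\theta$.

\subsection{Remarks on the results}
Since kernels are bounded, Theorem~\ref{t:clt} implies that $m(\xi;\theta)=\lim\E\xi(T_{n,g})$. It is thus the expectation of $\xi$ in the hyperbolic local limit found in \cite{BL}.

Letting $\theta\to0$ formally in Theorem~\ref{t:count} gives
\[
3\sqrt5\,\pi^{-3/2}n^{-5/2}\Big(\frac{en^5}{240g}\Big)^{g/2}\Lambda^{-n}.
\]
This agrees with the fixed-genus formula of \cite{G} combined with the asymptotics of the map constants $t_g$ \cite{BGR,GLM}. It is an independent check of our constant, but we have not proved either theorem when $g/n$ tends to $0$ or $1/2$.

Finally, Theorem~\ref{t:clt} asserts convergence in distribution only. Our copies of a pattern may have identifications on their boundary. Requiring the boundary to be a simple cycle is not a condition of finite range in the dual graph, and we have not treated that variant.

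\end{document}
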